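# β-ensembles in the neighborhood of a closing gap

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two groups of nonintersecting walks meeting at a tacnode correspond, by Fourier transform, to a random matrix spectrum in which a gap is closing. For β = 2 the eigenvalues near such a point form a determinantal process governed by Painlevé II. We find the limit for every β > 0. It is the spectrum of a Dirac operator on the half-line with a random complex potential $q$, whose law is formally

$$\exp\Big(-\frac\beta2\int_0^\infty\big(|q'|^2+(\sigma-x)|q|^2+|q|^4\big)\,dx\Big)\,Dq,\qquad q(x)\sim\frac1x\ \text{ as }x\to0 .$$

The exponent is the action of the second Painlevé equation. We construct this field, prove that it is unique, and show that the limit is universal. It governs the Gross–Witten–Wadia ensemble on the circle, and every analytic β-ensemble on the line in which two cuts merge generically into a single interval.

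## 1. Introduction

Large families of nonintersecting paths and the spectra of large random matrices share a short list of local limits. The sine process appears where the density is positive, and the Airy process appears at a regular edge. The other entries of the list describe changes of shape. Adler, Ferrari and van Moerbeke [1] found the one that occurs when two groups of nonintersecting random walks just touch, the *tacnode process*. Brownian versions were obtained in [14, 16, 21], and its statistics are still being worked out [34].

The finite system in [1] is also a matrix model. Its one-time kernel is the Fourier transform of a Christoffel–Darboux kernel on the unit circle. Thus the momenta of the inner walkers are the eigenvalues of the unitary model of Gross and Witten [20] and Wadia [31]. The two outer groups touch exactly when a gap in this spectrum closes. The eigenvalue density then vanishes quadratically at one point, and the spacing there is of order $n^{-1/3}$.

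The closing of a gap is one of the basic phase transitions of matrix models. For β = 2 it is described by Painlevé II. This was found on the circle by Baik, Deift and Johansson [3], and for quartic potentials on the line by Bleher and Its [7]. Claeys and Kuijlaars [13] proved universality for analytic potentials. These results rest on the determinantal structure.

For general β, the limits at regular points are spectra of random operators [15, 26, 30], and they are universal [4, 9, 24, 27]. The universality theorems exclude points where the density has an interior zero. In that case there are results on global fluctuations [5]. To our knowledge no local limit was known, or had been constructed, for any β ≠ 2, including β = 1 and β = 4.

The question behind this paper is whether the transition seen in [1] survives without determinants. We show that it does for all β > 0, and we identify the limit. The Painlevé transcendent is replaced by a random field, the Gibbs measure of the Painlevé action at inverse temperature β. The eigenvalues converge to the spectrum of the Dirac operator with this potential (Theorem 2.2), and the limit does not depend on the model (Theorem 2.3).

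The proof starts from the coordinates of Killip and Nenciu [23], in which the circular model is a nearest-neighbor spin chain. This representation is known; see, for example, [18]. Krishnapur, Rider and Virág [24] analyzed an analogous chain at a regular edge, using its convexity. Our chain is not convex, and we identify its limit through a Gibbs property, in the spirit of the characterization of the Airy line ensemble in [2]. Uniqueness comes from a coupling of two copies, related to Ginibre's duplicate variables [19].

For universality we condition on distant particles, as in [9], and change variables, as in [4, 27]. We use them to turn an interval of the line into a circle. The resulting weight is singular where the two ends are glued, and we do not show that it is close to a constant. We show that its gradient with respect to the first $O(n^{1/3})$ spins is small, which is enough to preserve the Gibbs property.

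### Outline

Section 2 contains the models and the results. In Section 3 we study the finite chain, and in Section 4 we prove that its limit is unique. Section 5 deduces the convergence of the eigenvalues. Section 6 proves a rigidity estimate on the line, and Section 7 proves universality. Facts about orthogonal polynomials and Gaussian measures are collected in the Appendix.

## 2. Model and results

Fix β > 0 and σ ∈ ℝ. Point processes converge in law for the vague topology.

The circular model consists of $n$ angles $\theta_j\in[-\pi,\pi)$ with law

$$\mathbb P_{n,t}(d\theta)\propto\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta\prod_j e^{-\beta t\cos\theta_j}\,d\theta_j. \tag{2.1}$$

For $2t\le n$ the equilibrium density of particles is $(n-2t\cos\theta)/2\pi$, so the transition takes place at $2t=n$ and $\theta=0$. We use the scaling

$$N=t^{1/3}\to\infty,\qquad \frac{n-2t}{N}\to\sigma,\qquad \Xi_n=\sum_j\delta_{N\theta_j}. \tag{2.2}$$

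For β = 2 this is the momentum distribution of the walks in [1], rotated by π. Our $t$ is their $2t$, and our σ is their $\tilde\sigma$.

To describe the limit, take a complex Brownian bridge on $[x,y]$ whose real and imaginary parts have variance $1/\beta$ per unit time. Reweight its law by

$$\exp\Big(-\frac\beta2\int_x^y\big((\sigma-s)|q(s)|^2+|q(s)|^4\big)\,ds\Big) \tag{2.3}$$

and normalize. We call the result a *weighted bridge*. A *Painlevé field* is a random continuous function $q:(0,\infty)\to\mathbb C$ with three properties:

- **(G)** For all $0<x<y$, given $q$ outside $(x,y)$, its restriction to $[x,y]$ is the weighted bridge from $q(x)$ to $q(y)$.
- **(E)** $xq(x)\to1$ in probability as $x\to0$.
- **(T)** $\sup_{x\ge1}\mathbb E|q(x)|^2/x<\infty$.

The Euler–Lagrange equation of the action is $q''=(\sigma-x)q+2|q|^2q$, which for real $q$ is Painlevé II.

**Theorem 2.1.** *A Painlevé field exists, and its law is unique. It satisfies*

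$$\mathbb E|q(x)-1/x|^2\le Cx,\qquad 0<x\le1. \tag{2.4}$$

Given this field, consider on $L^2((0,\infty);\mathbb C^2)$ the operator

$$\mathcal D=2\begin{pmatrix}-i\,\partial_x& i\,\bar q(x)\\ -i\,q(x)& i\,\partial_x\end{pmatrix}. \tag{2.5}$$

**Theorem 2.2.** *Almost surely $\mathcal D$ is essentially self-adjoint on smooth functions with compact support, and its spectrum is discrete. Let $\Xi_{\beta,\sigma}$ be the point process of its eigenvalues. Under $\mathbb P_{n,t}$ and the scaling (2.2), $\Xi_n$ converges to $\Xi_{\beta,\sigma}$.*

Now consider $n$ points on the line with density proportional to

$$\prod_{j<k}|x_j-x_k|^\beta\prod_j e^{-\beta nV_n(x_j)/2},\qquad V_n=V+n^{-2/3}W. \tag{2.6}$$

Here $V$ and $W$ are continuous, $W$ is bounded, and $\liminf_{|x|\to\infty} V(x)/(2\log|x|)>1$. We assume the following.

1. The equilibrium measure $\rho(x)dx$ of $V$ is supported on an interval $[E_-,E_+]$, near which $V$ and $W$ are real analytic.
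2. We have $\rho(x)=Q(x)\sqrt{(x-E_-)(E_+-x)}/2\pi$. The analytic function $Q$ is positive on $[E_-,E_+]$, except for a zero of order two at $0\in(E_-,E_+)$.
3. The function $V(x)-2\int\log|x-y|\rho(y)dy$, which is constant on the support, is strictly larger outside it.

An example is $V=x^4/4-x^2$, with $\rho=x^2\sqrt{4-x^2}/2\pi$. The response of the density to $W$ is

$$\rho_1(x)=\frac{1}{2\pi^2\sqrt{(x-E_-)(E_+-x)}}\ \mathrm{p.v.}\!\int_{E_-}^{E_+}\frac{W'(y)\sqrt{(y-E_-)(E_+-y)}}{y-x}\,dy .$$

It has integral zero and satisfies $2\,\mathrm{p.v.}\!\int\rho_1(y)dy/(x-y)=W'(x)$ on $(E_-,E_+)$.

**Theorem 2.3.** *Put $c_V=(\pi\rho''(0))^{1/3}$ and $\sigma=2\pi\rho_1(0)/c_V$. For every β > 0, under (2.6),*

$$\sum_j\delta_{c_Vn^{1/3}x_j}\ \longrightarrow\ \Xi_{\beta,\sigma}.$$

For β = 2 the limit is therefore, up to a change of scale, the Painlevé II process of [7, 13]. The realization of that process as the spectrum of (2.5) also appears to be new. We do not treat supports with further components, or dynamics in time.

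## 3. Finite system

Let $\gamma_1,\dots,\gamma_n$ be independent Gamma variables with shape β/2 and mean 1, independent of the angles. Put

$$z_j=e^{i\theta_j},\qquad \mu_j=\gamma_j\Big/\sum_i\gamma_i,\qquad \mu=\sum_j\mu_j\delta_{z_j}.$$

Let $-a_0,\dots,-a_{n-1}$ be the Verblunsky coefficients of μ, and set $a_{-1}=1$.

For $t=0$, Killip and Nenciu [23] proved that these coefficients are independent. For $k\le n-2$, $a_k$ has density proportional to $(1-|a|^2)^{c_k}$ on the unit disc, where $c_k=\beta(n-k-1)/2-1$. The last coefficient is uniform on the circle. By (A.2), their density under $\mathbb P_{n,t}$ is proportional to

$$\prod_{k=0}^{n-2}(1-|a_k|^2)^{c_k}\,\exp\Big(\beta t\,\mathrm{Re}\sum_{k=0}^{n-1}a_{k-1}\bar a_k\Big). \tag{3.1}$$

So, given the other coefficients, those with $k_1<k<k_2$ have density proportional to

$$\exp\Big(-\frac{\beta t}2\sum_{k_1<k\le k_2}|a_k-a_{k-1}|^2-\sum_{k_1<k<k_2}U_k(a_k)\Big), \tag{3.2}$$

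where $U_k(a)=-c_k\log(1-|a|^2)-\beta t|a|^2$. We write $\pi_K$ for this law when $k_1=-1$ and $k_2=K$. It depends on the boundary value $a_K$.

The weights and coefficients can be defined in the same way for any law of $n$ distinct angles. Under the scaling (2.2), we call a sequence of such laws **locally critical** if the following holds for every integer $X\ge1$, with $K=\lceil XN\rceil$: the conditional law of $(a_k)_{0\le k<K}$ given $(a_k)_{k\ge K}$ differs from $\pi_K$ by $o(1)$ in expected total variation. The laws $\mathbb P_{n,t}$ are locally critical.

Put $a_k^\circ=1/(k+2)$. This sequence has $a^\circ_{-1}=1$ and solves

$$\Delta a_k:=a_{k+1}+a_{k-1}-2a_k=f(a_k),\qquad f(a)=\frac{2|a|^2a}{1-|a|^2}. \tag{3.3}$$

**Lemma 3.1.** *Fix $X\ge1$. For $n$ large, $k\le XN$, $K\ge(X+1)N$ and any value of $a_K$, we have under $\pi_K$*

$$\mathbb E|a_k|^2\le C\Big(\frac X{N^2}+\frac1{(k+1)^2}\Big),\qquad \mathbb E|a_k-a_k^\circ|^2\le C_X\frac{k+1}{N^3}. \tag{3.4}$$

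*The constant $C$ does not depend on $X$.*

*Proof.* Put $\epsilon=\sqrt X/N$, and let ℓ be an even integer nearest to $c/\epsilon$, where $c$ is a small constant. Take a window $[k_1,k_2]$ of length ℓ, centered at $k$ if $k\ge\ell/2$ and starting at $-1$ otherwise. It suffices to prove (3.4) given the values at its ends. Let $d_i$ be the distance from $i$ to the ends, and let $A_i$ be the conditional mean of $a_i$.

*Step 1: Fluctuations.* The function $U_i$ is the sum of the convex function $c_i(-\log(1-|a|^2)-|a|^2)$ and of $(c_i-\beta t)|a|^2$, where $|c_i-\beta t|\le Ct\epsilon^2$. A sequence $y$ vanishing at the ends satisfies $\sum|y_i|^2\le\ell^2\sum|y_i-y_{i-1}|^2$. So for small $c$ the energy in (3.2) remains convex after half of its gradient term is removed.

By the Brascamp–Lieb inequality [11], a log-concave factor can only decrease the centered absolute moments of a linear functional of a Gaussian vector. Hence

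$$\mathbb E|a_i-A_i|^p\le C_p(d_i/t)^{p/2}\le C_p'\epsilon^p,\qquad p\ge1. \tag{3.5}$$

*Step 2: An equation for the means.* Multiply (3.1) by $1-|a_i|^2$, differentiate in $\bar a_i$ and integrate. This gives the discrete Painlevé II equation in expectation:

$$(n-i-1)A_i=t\,\mathbb E\big[(1-|a_i|^2)(a_{i-1}+a_{i+1})\big].$$

Since $(n-i-1)/t=2+O(\epsilon^2)$, expansion around the means and (3.5) yield

$$2A_i=\big(1-|A_i|^2+O(\epsilon^2)\big)(A_{i-1}+A_{i+1})+O(\epsilon^2|A_i|+\epsilon^3).$$

In particular $|A_i|\le1-|A_i|^2+o(1)$, so $|A_i|\le0.7$ inside the window. After division,

$$\Delta A_i=f(A_i)+e_i,\qquad |e_i|\le C(\epsilon^2|A_i|+\epsilon^3). \tag{3.6}$$

*Step 3: A barrier.* By (3.6), $\Delta|A_i|\ge|A_i|^3$ wherever $|A_i|\ge C'\epsilon$. For a large constant $C_1$, the sequence

$$B_i=C_1\big((i-k_1+1)^{-1}+(k_2-i+1)^{-1}\big)$$

exceeds 1 at the ends, exceeds $C'\epsilon$ everywhere, and satisfies $\Delta B_i<B_i^3$. At a positive maximum of $|A|-B$ we would have $|A_i|^3\le\Delta|A_i|\le\Delta B_i<|A_i|^3$. Thus $|A_i|\le C/d_i$. With (3.5), this proves the first bound in (3.4), and the second one for $k\ge\ell/2$.

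*Step 4: The initial layer.* Let $k_1=-1$ and $u_i=|A_i-a_i^\circ|$. The map $f$ is the gradient of a convex function, so (3.3) and (3.6) give

$$\Delta u_i\ge-|e_i|\ge-C\epsilon^2/(i+1)\qquad\text{for } 0\le i<\ell/2.$$

Also $u_{-1}=0$ and $u_{\ell/2}\le C\epsilon$. The Green function of $-\Delta$ on this interval is at most $\min(i+1,k+1)$. Therefore

$$u_k\le C\epsilon^2(k+1)\Big(1+\log\frac{\ell}{k+1}\Big)\le C\epsilon^{3/2}(k+1)^{1/2}.$$

Together with (3.5), this completes the proof. ∎

Define $q_n(k/N)=Na_k$, and interpolate linearly.

**Lemma 3.2.** *For a locally critical sequence, $q_n$ is tight for locally uniform convergence on $(0,\infty)$. Every limit point is a Painlevé field and satisfies (2.4). Moreover,*

$$\lim_{\eta\to0}\limsup_{n\to\infty}\mathbb P\Big(\sum_{k\le\eta N}|a_k-a_k^\circ|>\eta\Big)=0. \tag{3.7}$$

*Proof.* On any bounded range of $k/N$, we may replace the law of the coefficients by a mixture of the laws $\pi_K$. Lemma 3.1 then gives (3.7), and shows that $q_n(x)$ is tight for each $x>0$.

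The Gaussian factor in (3.2) is the law of the Brownian bridge in (G), sampled with mesh $1/N$. We have $U_k\ge-C/N$. When $k/N\to x$, we also have, locally uniformly,

$$NU_k(q/N)\to\frac\beta2\big((\sigma-x)|q|^2+|q|^4\big).$$

So the law (3.2) converges to the weighted bridge whenever the rescaled boundary values converge. This gives tightness and property (G) for limit points. Properties (T), (2.4) and (E) follow from (3.4) and Fatou's lemma. ∎

## 4. Uniqueness of the Painlevé field

*Proof of Theorem 2.1.* Existence and (2.4) follow from Lemma 3.2. For uniqueness we use the following observation. If $Z>0$ is a process with $\mathbb EZ(x)\le Cx$ for $x\ge1$, then

$$\int_1^\infty\frac{dx}{Z(x)}=\infty\quad\text{almost surely.} \tag{4.1}$$

Indeed, the variables $I_j=4^{-j}\int_{2^j}^{2^{j+1}}Z$ have bounded means. By Cauchy–Schwarz, the integral up to $2^J$ is at least $\sum_{j<J}I_j^{-1}\ge J^2/\sum_{j<J}I_j$, which tends to infinity in probability.

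*Step 1: Removing the phase.* A Painlevé field almost surely has no zero, by (G). Write $q=re^{i\psi}$ and $\tau(x,y)=\int_x^y ds/(\beta r^2)$. The phase of a planar Brownian motion is an independent Brownian motion on the circle run with the clock τ, and the weight (2.3) depends only on $r$.

Condition on $q$ outside $(x,X)$. Then $r$ is a two-dimensional Bessel bridge, reweighted by (2.3) and by the circular heat kernel at time $\tau(x,X)$, evaluated at $\psi(X)-\psi(x)$. Given $r$, the phase is a Brownian bridge on the circle.

Now fix $y>x$ and let $X\to\infty$. By (T) and (4.1), $\tau(y,X)\to\infty$, so the heat kernel converges uniformly to a constant. This has two consequences.

- Given $r$ outside $(x,y)$, its restriction to $[x,y]$ is the Bessel bridge reweighted by (2.3) alone.
- Given $r$ and $\psi(x)$, the phase after $x$ is a free Brownian motion with clock τ.

Since $\psi(x)\to0$ in probability as $x\to0$, the law of $r$ determines the law of $q$.

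*Step 2: Two copies.* Let $r_1,r_2$ be the moduli of two independent Painlevé fields, possibly with different laws. Put

$$S=r_1^2+r_2^2,\qquad \xi=(r_1^2-r_2^2)/S .$$

For two independent Bessel processes, with $d(r_i^2)=2\beta^{-1}dx+2\beta^{-1/2}r_i\,dB_i$, Itô's formula gives

$$d\langle\xi\rangle=\frac{4(1-\xi^2)}{\beta S}dx,\qquad d\langle\xi,S\rangle=0,\qquad \text{drift of }\xi=-\frac{4\xi}{\beta S}.$$

Thus ξ is a Legendre diffusion, with generator $\partial_\xi(1-\xi^2)\partial_\xi$, independent of $S$ and run with the clock $T(x,y)=\int_x^y2\,ds/(\beta S)$. This is the skew product of [32].

The sum of the two potentials in (2.3) is $(\sigma-s)S+S^2(1+\xi^2)/2$. So, given $S$ and given ξ outside $(x,y)$, the process ξ on $[x,y]$ is a Legendre bridge reweighted by

$$\exp\Big(-\frac\beta4\int_x^yS^2\xi^2\,ds\Big). \tag{4.2}$$

The nonconvex part of the potential has disappeared. The weight (4.2) is even in ξ and decreasing in $|\xi|$.

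*Step 3: The copies meet.* Let $p_T(a,b)$ be the Legendre heat kernel, and let $\mathsf K(a,b)$ be the kernel on $[x,y]$ with the weight (4.2). For $a,b>0$ put $\mathsf K_\pm(a,b)=\mathsf K(a,b)\pm\mathsf K(a,-b)$, and define $p_\pm$ in the same way. By reflection, $\mathsf K_-$ is the contribution of paths without a zero, and $\mathsf K_+$ is the kernel of $|\xi|$.

The transition density of a one-dimensional diffusion is totally positive of order two [22]. Hence the finite-dimensional laws of the unweighted bridge of $|\xi|$ satisfy the FKG inequality [17], and by approximation so does the bridge. Avoiding zero is an increasing event for $|\xi|$, whereas (4.2) is decreasing. Therefore $\mathsf K_-/\mathsf K_+\le p_-/p_+$. Since $\mathsf K_+\le2\mathsf K(a,b)$, we obtain

$$\mathbb P\big(\xi\ne0\text{ on }[x,y]\ \big|\ S,\xi(x),\xi(y)\big)\le2\,\frac{p_-}{p_+}\big(|\xi(x)|,|\xi(y)|\big), \tag{4.3}$$

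with the kernels taken at time $T(x,y)$.

The kernel $p_T$ is positive and continuous on $[-1,1]^2$, and converges uniformly to $1/2$ as $T\to\infty$. By (4.1), the right side of (4.3) tends to zero as $y\to\infty$. It also tends to zero in probability as $x\to0$, because $\xi(x)\to0$ by (E) while $T(x,y)$ increases. So almost surely ξ has zeros arbitrarily near 0 and arbitrarily near ∞.

*Step 4: Exchanging the copies.* Fix $0<x'<x<y<y'$, and let $H$ be the event that ξ vanishes somewhere in $[x',x]$ and somewhere in $[y,y']$. By reflection, the part of $\mathsf K(a,b)$ coming from paths that hit zero is even in each of $a$ and $b$. Given $S$ and the endpoints at $x',y'$, the law of $\xi|_{[x,y]}$ restricted to $H$ is therefore invariant under $\xi\mapsto-\xi$.

By Step 3, $\mathbb P(H)\to1$ as $x'\to0$ and $y'\to\infty$. The map $\xi\mapsto-\xi$ exchanges $r_1$ and $r_2$, so they have the same law on $[x,y]$. ∎

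## 5. Asymptotics of the spectrum

Theorem 2.2 is contained in the next statement and its proof.

**Proposition 5.1.** *For every locally critical sequence, $\Xi_n$ converges to $\Xi_{\beta,\sigma}$.*

*Proof.* By Lemma 3.2, Theorem 2.1 and the Skorokhod representation, we may assume that almost surely $q_n\to q$ locally uniformly and

$$\lim_{\eta\to0}\limsup_n\sum_{k\le\eta N}|a_k-a_k^\circ|=0 .$$

By (2.4), $q-1/x$ is integrable near 0. We use the notation of the Appendix, with $z=e^{i\lambda/N}$.

*Step 1: The solution from the left.* Consider

$$P'=i\lambda P+\bar qP_*,\qquad P_*'=qP,\qquad \lim_{x\to0}(P,P_*)/x=(1,1). \tag{5.1}$$

For $q=1/x$ and $\lambda=0$, the propagator of $(P,P_*)/x$ from $s$ to $x$ is symmetric, with eigenvalues 1 and $(s/x)^2$. So (5.1) is a Volterra equation whose kernel is bounded by $|\lambda|+|q(s)-1/s|$. It has a unique solution, entire in λ.

The function $e^{-i\lambda x/2}(P,P_*)$ solves $\mathcal Du=\lambda u$. The Wronskian of two solutions is constant, so an independent solution has size at least $c/x$ near 0. Thus $\mathcal D$ is in the limit point case at 0. A Dirac operator is always in the limit point case at infinity [33], so $\mathcal D$ is essentially self-adjoint.

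We claim that, locally uniformly in $x>0$ and $\lambda\in\mathbb C$,

$$\frac{\sqrt2}N\big(\varphi_k,\varphi_k^*\big)(z)\to(P,P_*)(x,\lambda),\qquad k=\lfloor xN\rfloor. \tag{5.2}$$

Divide $(\varphi_k,\varphi_k^*)$ by $\sqrt{(k+1)(k+2)/2}$. By (A.1), the matrix of one step becomes

$$\frac1{1+a_k^\circ}\begin{pmatrix}1&a_k^\circ\\a_k^\circ&1\end{pmatrix}+O\Big(|a_k-a_k^\circ|+\frac{|\lambda|}N\Big).$$

The first matrix has norm one and fixes $(1,1)$. Hence, at $k=\lfloor\eta N\rfloor$, the normalized vector tends to $(1,1)$ as $n\to\infty$ and then $\eta\to0$. Beyond this index, (A.1) is an Euler scheme for (5.1). This proves (5.2).

From now on let $k=\lfloor N\rfloor$. Then $b_k(z)\to b(\lambda):=P(1,\lambda)/P_*(1,\lambda)$. Since

$$|P_*(1,\lambda)|^2-|P(1,\lambda)|^2=2\,\mathrm{Im}\lambda\int_0^1|P|^2,$$

we have $|b|<1$ for $\mathrm{Im}\lambda>0$. For real λ, we have $|b|=1$ and $P(1,\lambda)\ne0$.

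*Step 2: The solution from the right.* Let $\mathrm{Im}\lambda>0$. Two Schur functions with the same first $L$ parameters differ by at most $2|z|^L$. So $f_k(z)$ changes by at most $2e^{-(X-1)\mathrm{Im}\lambda}+o(1)$ if the recursion (A.4) is started from the value 0 at index $\lfloor XN\rfloor$. That recursion is an Euler scheme for

$$f'=-i\lambda f+q-\bar qf^2 .$$

Letting $X\to\infty$, we find that $f_k(z)$ converges to the value $f(\lambda)$ at $x=1$ of a solution with modulus at most one on $[1,\infty)$.

This Riccati equation is the equation for $u_2/u_1$ when $\mathcal Du=\lambda u$. We have $(|u_2|^2-|u_1|^2)'=\mathrm{Im}\lambda\,|u|^2$, so a solution with $|u_2|\le|u_1|$ is square integrable at infinity. Thus $f$ is the Weyl function at $x=1$.

*Step 3: The spectral measure.* It follows that

$$H_n(\lambda):=\frac{1+b_kf_k}{1-b_kf_k}\ \longrightarrow\ H(\lambda):=\frac{1+bf}{1-bf},\qquad \mathrm{Im}\lambda>0 .$$

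Up to a constant factor, $H$ is the trace of the Weyl–Titchmarsh matrix of $\mathcal D$ at $x=1$. So the measure representing $H$ has support $\mathrm{spec}\,\mathcal D$; see [33].

By (A.5), $\mathrm{Re}\,H_n(\lambda)$ is the integral of $2\,\mathrm{Im}\lambda/|\lambda-s|^2$ against the periodic extension of $\sum_jN\mu_j|\varphi_k(z_j)|^2\delta_{N\theta_j}$. These measures therefore converge vaguely to the measure representing $H$. Dividing by $|P(1,\cdot)|^2$ and using (5.2), we get

$$\tau_n:=\frac t2\sum_j\mu_j\delta_{N\theta_j}\ \longrightarrow\ \tau,\qquad \mathrm{supp}\,\tau=\mathrm{spec}\,\mathcal D, \tag{5.3}$$

where τ is a function of $q$.

*Step 4: Removing the weights.* Since $t/(2\sum\gamma_i)\to1/4$, the measure $\sum\gamma_j\delta_{N\theta_j}$ converges in law to $4\tau$. For a continuous $g\ge0$ with compact support, averaging over the $\gamma_j$ gives

$$\mathbb E\,e^{-\sum g(N\theta_j)}=\mathbb E\exp\Big(-\frac\beta2\sum_j\gamma_j\big(e^{2g(N\theta_j)/\beta}-1\big)\Big)\to\mathbb E\exp\Big(-2\beta\int(e^{2g/\beta}-1)\,d\tau\Big).$$

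Hence $\Xi_n$ converges to a point process $\Xi$ whose law depends only on β and σ. Giving its points independent Gamma weights produces the law of $4\tau$. In particular $\mathrm{spec}\,\mathcal D$ is discrete and has the law of the support of Ξ. It remains to show that Ξ has no multiple points, and for this we may work under $\mathbb P_{n,t}$.

*Step 5: An anticoncentration estimate.* Let $\lambda_n\in[-L,L]$ and $u_n\in\mathbb C\cup\{\infty\}$ be functions of $(a_i)_{i\ge k}$. Regarding $b_k$ as a function of λ, we claim that

$$\lim_{\eta\to0}\limsup_n\mathbb P\big(|b_k(\lambda_n)-u_n|\le\eta\big)=0. \tag{5.4}$$

Let $(q,\lambda,u)$ be a joint limit point. By the proof of Lemma 3.2, given $\lambda$, $u$ and $q$ outside $(1/2,1)$, the field on $[1/2,1]$ is a weighted bridge. We must show that $\mathbb P(b(\lambda)=u)=0$.

The phase ω of $P/P_*$ solves $\omega'=\lambda-2\,\mathrm{Im}(qe^{i\omega})$. Its derivative at $x=1$ in the direction $h\in C_c^\infty(1/2,1)$ is

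$$-2|P(1)|^{-2}\int\mathrm{Im}\big(h\,e^{i\omega}\big)|P|^2\,dx .$$

This is nonzero for some $h$ in a fixed countable family. On each line $q+sh$, there are only countably many $s$ at which $b=u$ and this derivative is nonzero. The conditional law of the bridge along such lines has a density. This proves (5.4).

*Step 6: Simplicity.* Suppose that Ξ has a multiple point in $(-L,L)$ with positive probability. Then there are $\delta_n\to0$ such that, with probability bounded below, two points of $\Xi_n$ lie in an interval of length $\delta_n$ in $[-L,L]$.

The points of $\Xi_n$ are the real solutions of $b_kf_k=1$. The phases of both factors increase with λ, and the phase of $b_k$ is equicontinuous by (5.2). So for suitable $\eta_n\to0$ the following event $\mathcal E_n$ has probability bounded below: the phase of $f_k$ increases by at least $2\pi-\eta_n$ on some interval $[\lambda_n,\lambda_n+\delta_n]\subset[-L,L]$. This event and the first such $\lambda_n$ are functions of $(a_i)_{i\ge k}$.

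Apply (5.4) with $u_n=1/f_k(\lambda_n)$. On $\mathcal E_n$, up to probability $o(1)$, the interval then contains a point of $\Xi_n$.

Apply (5.4) again with $u_n=1/f_k(\lambda_n+i\delta_n)$. It shows that $H_n(\lambda_n+i\delta_n)$ is tight. By the Poisson representation in Step 3, $\tau_n([\lambda_n,\lambda_n+\delta_n])\to0$ in probability.

So, with probability bounded below, $\tau_n$ has an atom in $[-L,L]$ whose mass tends to zero. This is impossible, because the number of these atoms is tight and their masses are $(1+o(1))\gamma_j/4$, with the $\gamma_j$ independent of the positions. ∎

## 6. Rigidity on the line

We turn to (2.6). An event has *overwhelming probability* if its complement has probability $O(n^{-L})$ for every $L$. We write $Y\prec Z$ if, for every $\delta>0$, the bound $|Y|\le n^\delta Z$ has overwhelming probability. Put

$$\rho_n=\rho+n^{-2/3}\rho_1,\qquad \nu=\sum_j\delta_{x_j}-n\rho_n(x)\,dx .$$

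The signed density $\rho_n$ has integral one, and $2\,\mathrm{p.v.}\!\int\rho_n(y)dy/(x-y)=V_n'(x)$ on $(E_-,E_+)$.

**Proposition 6.1.** *We have $\sup_x|\nu((-\infty,x])|\prec n^{1/4}$.*

Any exponent below $1/3$ would be enough for Section 7. We use two standard facts.

First, the probability of a particle outside a fixed neighborhood of $[E_-,E_+]$ is exponentially small [8, Section 3.1]. We may therefore modify $V$ and $W$ away from the support, so that $V$ is smooth and quadratic at infinity and $W$ is smooth with compact support.

Second, for $W=0$ and a Lipschitz function $g$, the concentration inequality of [25] gives

$$\mathbb P\Big(\Big|\int g\,d\nu\Big|>u\Big)\le\exp(Cn\log n-cu^2),$$

with constants depending on the Lipschitz norm. Applied to $g=W$, it shows that the density of (2.6) with respect to the ensemble with $W=0$ has second moment $e^{O(n\log n)}$. By Cauchy–Schwarz the inequality extends to (2.6). Thus, uniformly for $g$ of bounded Lipschitz norm,

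$$\int g\,d\nu\prec n^{1/2}. \tag{6.1}$$

*Proof of Proposition 6.1.* We work in a complex neighborhood of the support in which $V,W,Q$ are analytic and $Q$ vanishes only at 0. Functions of a particle position are understood to be cut off smoothly outside a small neighborhood of the support. This affects the identities below only on an event of exponentially small probability, on which all terms are polynomially bounded. Bounds with overwhelming probability are made uniform in $z$ by a net of polynomial size.

Let $G$ and $G_n$ be the transforms $\int(z-x)^{-1}$ of $n^{-1}\sum\delta_{x_j}$ and of $\rho_n$. Put

$$s=G-G_n,\qquad \Lambda=G-V_n'/2,\qquad \Lambda_n=G_n-V_n'/2 .$$

With $w(z)=\sqrt{(z-E_-)(z-E_+)}\sim z$, we have

$$\Lambda_n=\Lambda_0+O(n^{-2/3}/|w|),\qquad \Lambda_0=-Qw/2 .$$

Define

$$\Psi=G^2-\frac1n\sum_j\frac{V_n'(x_j)}{z-x_j},\qquad R=-\frac1n\int\frac{V_n'(z)-V_n'(x)}{z-x}\,d\nu(x).$$

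Let $\Psi^\circ$ be the expression Ψ with $\rho_n$ in place of the empirical measure. It has no jump across $(E_-,E_+)$ and vanishes at infinity. Its only singularities are simple poles at $E_\pm$, which come from the square of the transform of $n^{-2/3}\rho_1$. Thus $\Psi^\circ=O(n^{-4/3}/|w|^2)$. Completing the square gives

$$\Lambda^2-\Lambda_n^2=s\,(2\Lambda_n+s)=R+\Psi-\Psi^\circ. \tag{6.2}$$

The function $R$ is analytic across the support and real on the real axis, and $R\prec n^{-1/2}$ by (6.1).

*Step 1: The loop equation.* We use moments of the loop equation, following [10]. Let $y=\mathrm{Im}\,z\ge1/n$ and $g_j=(z-x_j)^{-1}$. Integration by parts gives, for a smooth test function Θ,

$$\mathbb E\Big[\Big(\frac\beta2n^2\Psi+\Big(1-\frac\beta2\Big)\sum_jg_j^2\Big)\Theta\Big]=-\mathbb E\sum_jg_j\,\partial_j\Theta .$$

Put $Y=1+|\Lambda|/y$. Then $n^{-1}\sum|g_j|^2=|\mathrm{Im}\,G|/y\le CY$. Also $\partial_j\Psi=n^{-1}(2\Lambda g_j^2+O(1))$, so $\sum|g_j\partial_j\Psi|\le CY^2$. Taking $\Theta=\bar\Psi|\Psi|^{p-2}$, with $p$ even, and using Hölder's inequality, we get

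$$\|\Psi\|_p\le\frac{C_p}n\Big(1+\frac{\|\Lambda\|_p}y\Big). \tag{6.3}$$

Insertion in (6.2) gives

$$\|\Lambda\|_p\le C_p\Big(|\Lambda_n|+|\Psi^\circ|^{1/2}+\|R\|_p^{1/2}+n^{-1/2}+\frac1{ny}\Big). \tag{6.4}$$

Consequently

$$\Psi(z)\prec1/n\qquad\text{for $z$ near 0 with }\ y\ge\max(n^{-1/4},|z|^2). \tag{6.5}$$

On a fixed curve around the support, the $g_j$ are bounded, and the same argument gives $\Psi\prec1/n$ there too.

*Step 2: Reduction to two numbers.* On such a curve, $s\prec n^{-1/2}$. So (6.2) becomes $sw=-R/Q+O_\prec(1/n)$. The function $sw$ is analytic outside the curve and vanishes at infinity. Apply Cauchy's formula to it. The only contribution of $R/Q$ comes from its double pole at 0. Hence on a slightly larger curve

$$s\prec|R(0)|+|R'(0)|+1/n. \tag{6.6}$$

Since $R$ is a contour integral of $s$ against a bounded kernel, (6.6) also bounds $R$ and its derivatives near the support.

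*Step 3: Bounding the two numbers.* Put $\eta=\max(|R(0)|^{1/4},|R'(0)|^{1/3})$. We claim that $\eta\prec n^{-1/4}$.

Fix a small $\delta>0$ and restrict to the event on which all the preceding bounds hold with the factor $n^\delta$. Suppose that, for infinitely many $n$, this event contains a configuration with $\eta\ge n^{-1/4+\delta}$. Along these configurations $\eta\to0$. By (6.2), (6.5) and Step 2, along a subsequence,

$$\eta^{-4}\Lambda(\eta\zeta)^2\to-c\,\zeta^4+R_1\zeta+R_0$$

locally uniformly for $\mathrm{Im}\,\zeta>0$. Here $c>0$, and $R_0,R_1$ are real and not both zero.

By Montel's theorem the limit is the square of an analytic function in the upper half-plane. So its nonreal roots have even multiplicity. The sum of its four roots is zero, and so is the sum of their squares. The roots cannot all be real, since they would then all vanish. If they are $\zeta,\zeta,\bar\zeta,\bar\zeta$, the first relation makes ζ imaginary, and the second then fails. This contradiction proves the claim.

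We conclude that $s\prec n^{-3/4}$ on a fixed curve around the support, and that

$$R(z)\prec n^{-1}+n^{-3/4}|z|. \tag{6.7}$$

*Step 4: Counting particles.* Fix a small $\delta>0$. Let $x\in(E_-,E_+)$ satisfy $|x|\ge n^{-1/4+\delta}$ and $|x-E_\pm|\ge n^{-1/2+\delta}$. Put $z=x+iy$ and $y_0=n^{\delta-1}/|\Lambda_0(x)|$.

We have $|\Lambda_0(z)|\asymp|z|^2|w(z)|$, which is at least $c|\Lambda_0(x)|$, and is comparable to $|\Lambda_0(x)|$ at $y=y_0$. By (6.3), (6.4) and (6.7), for $y\ge y_0$,

$$R+\Psi-\Psi^\circ\prec n^{-1}+n^{-3/4}|z|+\frac{|\Lambda_0(z)|}{ny}.$$

The right side is smaller than $|\Lambda_0(z)|^2$ by a positive power of $n$. On the fixed curve $s$ is small. Continuity in $y$ and (6.2) therefore give

$$s(z)\prec\frac{n^{-1}+n^{-3/4}|z|}{|z|^2|w(z)|}+\frac1{ny},\qquad y\ge y_0. \tag{6.8}$$

The function $\int\log(z-u)\,d\nu(u)$ has derivative $ns$. Integrate $ns$ along the fixed curve from its right real point, and then down to $x+iy_0$. This yields

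$$\int\arg(x+iy_0-u)\,d\nu(u)\prec n^{1/4}.$$

To replace the argument by $\pi1_{u>x}$, note that

$$\Big|\pi1_{u>x}-\arg(x+iy_0-u)+y_0\,\mathrm{Re}\frac1{x+iy_0-u}\Big|\le\frac{Cy_0^2}{(x-u)^2+y_0^2}.$$

By (6.8), $ny_0|s(x+iy_0)|\prec n^\delta$. The right side, integrated against $\sum\delta_{x_j}+n|\rho_n|$, is at most $Cny_0(|\Lambda_0(x)|+|s(x+iy_0)|)\prec n^\delta$. Hence $\nu((x,\infty))\prec n^{1/4}$.

The excluded values of $x$ carry mass $O(n^{1/4+3\delta})$ for $n|\rho_n|$. They are covered by monotonicity of the counting function. Since δ is arbitrary, the proposition follows. ∎

## 7. Reshaping the line into a circle

*Proof of Theorem 2.3.* Fix $\delta=1/1000$ and put $D=n^{1/4+\delta}$.

*Step 1: The change of variables.* Let $F$ and $F_1$ be the primitives of ρ and $\rho_1$ that vanish at 0. For $M$ in an interval $[M_0,2M_0]$, with $M_0$ small, define $\chi_0$ near $[-\pi,\pi]$ by

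$$F(\chi_0(\theta))=M(\theta-\sin\theta)/2\pi .$$

Both $F$ and the right side vanish to exactly third order at 0. So $\chi_0$ is analytic, $\chi_0'>0$, and $\chi_0'(0)=(M/2)^{1/3}/c_V$. Put

$$\kappa=\frac{2\pi\rho_1(0)\chi_0'(0)}M,\qquad \chi_1=\frac{M\kappa\sin\theta/2\pi-F_1(\chi_0)}{\rho(\chi_0)} .$$

The numerator of $\chi_1$ vanishes to second order at 0, so $\chi_1$ is analytic. With $\chi=\chi_0+n^{-2/3}\chi_1$ and $g=1-\kappa n^{-2/3}$, we have, together with all derivatives,

$$\rho_n(\chi(\theta))\chi'(\theta)=M\frac{1-g\cos\theta}{2\pi}+O(n^{-4/3}). \tag{7.1}$$

Let $I=\chi([-\pi,\pi])$. Let $n'$ be the number of particles in $I$, and let $\theta_j=\chi^{-1}(x_j)$ be their angles. Put $t=gn'/2$ and $N=t^{1/3}$. By Proposition 6.1, $n'=Mn+O(D)$ with overwhelming probability, and we restrict to this event. Then

$$\frac{n'-2t}N\to\sigma,\qquad c_Vn^{1/3}\chi(\lambda/N)\to\lambda\quad\text{locally uniformly}. \tag{7.2}$$

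*Step 2: Keeping particles away from the seam.* Put $d(\theta)=\cos(\theta/2)$ and $T=n^{-1}\sum_{j}1/d(\theta_j)$. The ends of $I$ move with speed bounded below as $M$ varies. Averaging over $M$, we find a deterministic $M=M_n$ for which

$$\mathbb E\sum_j\frac1{\max(d(\theta_j),n^{-1-\delta})}\le Cn\log n .$$

For this choice, with probability tending to one no $d(\theta_j)$ is below $n^{-1-\delta}$, and $n^{-\delta}T\to0$ in probability.

Reweight the ensemble by $\exp(-n^{-\delta}T)$. This changes it by $o(1)$ in total variation, and preserves events of overwhelming probability. From now on we use the reweighted law. Under it, $T$ has polynomially bounded moments, and $T\le n^{2\delta}$ with overwhelming probability.

Condition on the particles outside $I$. The angles then have a density $\mathsf w$ with respect to $\mathbb P_{n',t}$. It is smooth, since it vanishes to infinite order when an angle reaches $\pm\pi$. Attach the weights $\mu_j$ as in Section 3. The coefficients $a_k$ then have the same density $\mathsf w$ with respect to (3.1), with $n'$ in place of $n$.

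Let $\mathcal G$ be the event on which

- $\sup_x|\nu((-\infty,x])|\le D$ and $T\le n^{2\delta}$;
- $\max_j\mu_j\le n^{\delta-1}$;
- μ and $(1-\cos\theta)d\theta/2\pi$ differ by at most $n^{\delta-1/2}$ on every arc.

By Proposition 6.1 and large deviation bounds for sums of Gamma variables, $\mathcal G$ has overwhelming probability.

*Step 3: The force on a particle.* Differentiating the ratio of the two densities gives $\partial_{\theta_j}\log\mathsf w=h(\theta_j)$, where

$$h(\theta)=\beta\sum_{\text{all }i}\mathsf k(\theta,x_i)+\Big(1-\frac\beta2\Big)\frac{\chi''}{\chi'}-\frac{\beta n}2V_n'(\chi)\chi'-\beta t\sin\theta-n^{-1-\delta}\Big(\frac1d\Big)',$$

$$\mathsf k(\theta,x)=\frac{\chi'(\theta)}{\chi(\theta)-x}-\frac{1_{x\in I}}2\cot\frac{\theta-\chi^{-1}(x)}2 .$$

The two poles of $\mathsf k$ at $x=\chi(\theta)$ cancel. The total variation of $\mathsf k(\theta,\cdot)$ is at most $C/d(\theta)$. For $|\theta|\le\pi/2$, that of $\partial_\theta\mathsf k(\theta,\cdot)$ is bounded.

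In the sum, write $\sum\delta_{x_i}=n\rho_n+\nu$. The first term of $\mathsf k$, integrated against $n\rho_n$, cancels the term with $V_n'$. By (7.1), the second term contributes $\beta Mng\sin\theta/2$, which cancels $-\beta t\sin\theta$ up to $O(D)\sin\theta$. The error in (7.1) contributes $n^{-1/3}$ times a function with at most logarithmic singularities at $\pm\pi$. The integral against ν is bounded by integration by parts. Thus, on $\mathcal G$,

$$\frac{|h(\theta_j)-h(0)|}{|z_j-1|}\le\frac{CD}{d(\theta_j)}. \tag{7.3}$$

On the whole space the left side is bounded by a polynomial in $n$ and $T$. This makes the complement of $\mathcal G$ negligible in all expectations below.

*Step 4: Orthogonal polynomials near the seam.* Let $J$ be the arc $|\theta|\ge\pi-1/2$. Fix $X$. We claim that on $\mathcal G$

$$\sum_{k\le K}|\varphi_k(z_0)|^2\le C(K+1)\qquad\text{for all }z_0\in J,\ K\le XN. \tag{7.4}$$

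It suffices to show that $|p(z_0)|^2\le C(K+1)\int|p|^2d\mu$ for every polynomial $p$ of degree at most $K$. Put $\tilde p=p\cdot((z+z_0)/2)^{LK}$, with $L$ a large fixed integer.

The factor $|z+z_0|/2$ is below $1/2$ for $|\theta|\le1/2$, and above $0.87$ on the arc of radius 1 around $z_0$. By the Remez inequality [6], the $L^2$ norm of $p$ on the circle is at most $C^{K+1}$ times its norm on that arc. So for large $L$, a fixed fraction of $\int|\tilde p|^2d\theta$ comes from $|\theta|\ge1/2$.

Bernstein's inequality gives $\int|\partial_\theta|\tilde p|^2|\,d\theta\le CK\int|\tilde p|^2d\theta$. Since $Kn^{\delta-1/2}\to0$, the last condition in $\mathcal G$ now yields

$$\int|p|^2d\mu\ge\int|\tilde p|^2d\mu\ge c\int|\tilde p|^2d\theta\ge\frac{c'}{K+1}|p(z_0)|^2 .$$

This proves (7.4).

Put $p_k(j)=\mu_j|\varphi_k(z_j)|^2$, so that $\sum_jp_k(j)=1$, and define

$$\mathsf H_k=\sum_jp_k(j)\frac{|h(\theta_j)-h(0)|}{|z_j-1|}.$$

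Split this sum according to whether $z_j\in J$. Since $\sum_j\mu_j/d(\theta_j)\le n^{3\delta}$ on $\mathcal G$, the bound (7.3) gives there, for any numbers $e_k\ge0$,

$$\sum_ke_k\mathsf H_k\le CD\sum_ke_k+CDn^{3\delta}\max_{z\in J}\sum_ke_k|\varphi_k(z)|^2. \tag{7.5}$$

In particular, by (7.4), $\mathsf H_k\le CDn^{3\delta}N=o(n)$ for $k\le XN$.

*Step 5: The coefficients stay away from the unit circle.* Fix $k\le XN$, and put $r=|a_k|$. By Lemma A.1, we may subtract $h(0)$ from the force, and

$$(1-r^2)|\partial_r\log\mathsf w|\le8\mathsf H_k .$$

For $r\ge0.7$, the quantity $(1-r^2)\partial_r$ of the logarithm of (3.1) is at most $2\beta t(1-r^2)-2c_kr\le-cn$.

Let $\phi\ge0$ be a bounded Lipschitz function vanishing for $r\le0.7$. Integration by parts with the vector field $\phi(r)(1-r^2)\partial_r$ gives

$$c'n\,\mathbb E\,\phi(r)\le\mathbb E|\phi'(r)|+O(n^{-L})\qquad\text{for every }L .$$

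Take for $\phi$ linear ramps from 0 to 1 across $L$ consecutive subintervals of $[0.7,0.8]$. Each step gains a factor $C_L/n$. Hence

$$\max_{0\le k\le XN}|a_k|\le0.8\quad\text{with overwhelming probability.} \tag{7.6}$$

*Step 6: The gradient is small.* Fix an integer $X_0\ge1$, and put

$$K_l=2^l\lceil X_0N\rceil,\qquad \Phi_l=N\max_{0\le k<K_l}|a_k-a_k^\circ|,\qquad 0\le l\le5 .$$

Let $\nabla_l$ be the gradient in the first $K_l$ coefficients, with the norm defined before Lemma A.1. Let $\zeta_l$ be a Lipschitz function of $\max_{0\le k<K_l}|a_k|$, equal to 1 below 0.8 and to 0 above 0.9. On the support of $\zeta_l$, Lemma A.1 gives

$$\|\nabla_l\log\mathsf w\|\le\frac CN\Big(\mathsf H_0+\sum_{k<K_l}|a_k|\mathsf H_k\Big).$$

Insert $|a_k|\le1/(k+2)+\Phi_l/N$, apply (7.5), and sum by parts using (7.4). On $\mathcal G$ the right side is at most

$$CN^{-1}Dn^{3\delta}(\log N+\Phi_l)\le Cn^{-1/13}(\log N+\Phi_l).$$

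By (7.6) the gradient of $\zeta_l$ is negligible. So $u_l=\zeta_l\mathsf w$ satisfies

$$\mathbb E\big[\|\nabla_lu_l\|/\mathsf w\big]\le Cn^{-1/13}(\log N+\mathbb E\Phi_l). \tag{7.7}$$

*Step 7: Iteration.* Given the outer particles and $(a_k)_{k\ge K_l}$, the first $K_l$ coefficients have law $\mathsf w\,\pi_{K_l}/\pi_{K_l}(\mathsf w)$.

For $l\ge1$, the function $\Phi_{l-1}$ has bounded Lipschitz constant for our norm. By Lemma 3.1 and the concentration in Lemma A.2, $\pi_{K_l}(\Phi_{l-1})\le C\log N$, uniformly in the boundary value. Apply (A.9) to $\Phi_{l-1}$ and $u_l$, divide by $\pi_{K_l}(\mathsf w)$, and average. With (7.6) and (7.7), this gives

$$\mathbb E\Phi_{l-1}\le C\log N+Cn^{-1/13}\,\mathbb E\Phi_l .$$

Trivially $\Phi_5\le Cn^{1/3}$. Five iterations give $\mathbb E\Phi_0\le C\log N$.

Now apply (A.8) to $u_0$. By (7.6) and (7.7), the expected total variation distance between $\pi_{K_0}$ and the conditional law of the first $K_0$ coefficients is $O(n^{-1/13}\log n)$.

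This holds for every $X_0$. So every subsequence has a further subsequence along which the conditional laws of the angles, given the outer particles, are almost surely locally critical. By Proposition 5.1, $\sum\delta_{N\theta_j}$ converges to $\Xi_{\beta,\sigma}$. The theorem follows from (7.2). ∎

## Appendix: Some properties of orthogonal polynomials and Gaussian measures

The following facts can be found in [28], where the Verblunsky coefficients are $\alpha_k=-a_k$. Let $\mu=\sum\mu_j\delta_{z_j}$ have $n$ atoms on the circle. Its orthonormal polynomials and their reversals start from $\varphi_0=\varphi_0^*=1$ and satisfy, for $k\le n-2$,

$$\varphi_{k+1}=\frac{z\varphi_k+\bar a_k\varphi_k^*}{\sqrt{1-|a_k|^2}},\qquad \varphi_{k+1}^*=\frac{\varphi_k^*+a_kz\varphi_k}{\sqrt{1-|a_k|^2}} . \tag{A.1}$$

The atoms are the zeros of $z\varphi_{n-1}+\bar a_{n-1}\varphi_{n-1}^*$, and

$$\sum_jz_j=-\sum_{k=0}^{n-1}a_{k-1}\bar a_k,\qquad \prod_jz_j=(-1)^n\bar a_{n-1},\qquad \mu_j^{-1}=\sum_{k<n}|\varphi_k(z_j)|^2 . \tag{A.2}$$

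The Blaschke products $b_k=z\varphi_k/\varphi_k^*$ and the Schur iterates $f_k$ obey

$$b_{k+1}=z\,\frac{b_k+\bar a_k}{1+a_kb_k},\qquad b_0=z, \tag{A.3}$$

$$f_k=\frac{zf_{k+1}-a_k}{1-\bar a_kzf_{k+1}},\qquad f_{n-1}=-a_{n-1}. \tag{A.4}$$

For each $k$, the atoms are the solutions of $b_kf_k=1$. Khrushchev's formula [28, Section 9.2] states that

$$\int\frac{e^{i\theta}+z}{e^{i\theta}-z}\,|\varphi_k|^2\,d\mu=\frac{1+b_kf_k}{1-b_kf_k}(z),\qquad |z|<1. \tag{A.5}$$

Let $K=O(N)$. On variations $y=(y_0,\dots,y_{K-1})$ of the first $K$ coefficients we use the norm

$$\|y\|^2=\beta t\sum_{k=0}^K|y_k-y_{k-1}|^2,\qquad y_{-1}=y_K=0 .$$

Gradients are measured in the dual norm. Note that $\max|y_k|\le C\|y\|/N$.

**Lemma A.1.** *Put $p_k=\mu_j|\varphi_k(z_j)|^2$. Under a variation $\delta a_k$, with $k\le n-2$,*

$$\delta\theta_j=\frac{2p_k}{1-|a_k|^2}\,\mathrm{Im}\big(\delta a_k\,(b_k(z_j)+\bar a_k)\big),\qquad \sum_j\delta\theta_j=0. \tag{A.6}$$

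*If $|a_k|\le0.9$ for all $0\le k<K$, then*

$$\|\nabla\theta_j\|\le\frac C{N|z_j-1|}\Big(p_0+\sum_{k<K}|a_k|p_k\Big). \tag{A.7}$$

*Proof.* On the circle write $b_k=e^{i\omega_k}$. By (A.3), $\omega_{k+1}=\theta+\omega_k-2\arg(1+a_kb_k)$. Hence

$$\frac{\partial\omega_{k+1}}{\partial\omega_k}=\frac{1-|a_k|^2}{|1+a_kb_k|^2}=\frac{|\varphi_k|^2}{|\varphi_{k+1}|^2}.$$

It follows that $\partial_\theta\omega_{n-1}=1/(\mu_j|\varphi_{n-1}|^2)$ at $z_j$. It also follows that the variation $\delta a_k$ changes $\omega_{n-1}$ by

$$-2\,\frac{|\varphi_{k+1}|^2}{|\varphi_{n-1}|^2}\,\mathrm{Im}\frac{\delta a_k\,b_k}{1+a_kb_k}.$$

The value of $\omega_{n-1}$ at an atom is fixed by $a_{n-1}$. This gives the first formula in (A.6). The second follows from the product in (A.2).

Put $v_k=p_kb_k(z_j)$. When $|a_k|\le0.9$, we have

$$v_{k+1}=z_jv_k+O(|a_k|p_k),\qquad p_{k+1}=p_k+O(|a_k|p_k),$$

and $\delta\theta_j=2\,\mathrm{Im}\big(\delta a_k(v_k+O(|a_k|p_k))\big)$. Summing the first relation bounds every partial sum of the $v_k$ by $C(p_0+\sum|a_k|p_k)/|z_j-1|$. By summation by parts, the dual norm of a gradient is at most $\sqrt{K/\beta t}\le C/N$ times its largest partial sum. This proves (A.7). ∎

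**Lemma A.2.** *Let $K\le XN$. Uniformly in $a_K$, the following hold for $\pi=\pi_K$, with constants depending on $X$. Every 1-Lipschitz function has Gaussian tails about its mean. For Lipschitz $u\ge0$ and 1-Lipschitz $\Phi\ge0$,*

$$\pi\big(|u-\pi(u)|\big)\le C\,\pi(\|\nabla u\|), \tag{A.8}$$

$$\pi(\Phi u)\le C\,\pi(\Phi)\,\pi(u)+C\,\pi(\|\nabla u\|). \tag{A.9}$$

*Proof.* The function $U_k$ is convex in $|a|^2$, with its minimum at a value $|a|^2=O(N^{-2})$. Replace it by its minimum inside that circle. It becomes convex in $a$, and changes by $O(1/N)$. So π has a density bounded above and below with respect to a measure $\hat\pi$ that is a log-concave factor times the standard Gaussian measure of our norm. The three statements are stable under such a change of density, so it suffices to prove them for $\hat\pi$.

By Caffarelli's theorem [12], $\hat\pi$ is the image of a standard Gaussian measure under a 1-Lipschitz map. For a standard Gaussian measure, the tail bound is the usual concentration inequality; see [29]. With $P_s$ the Ornstein–Uhlenbeck semigroup, one also has

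$$\mathrm{Cov}(\Phi,u)=\int_0^\infty\mathbb E\langle\nabla P_s\Phi,\nabla u\rangle\,ds .$$

The bound $\|\nabla P_s\Phi\|\le e^{-s}\,\mathrm{Lip}(\Phi)$ gives (A.9). The bound $\|\nabla P_s\Phi\|\le(e^{2s}-1)^{-1/2}\sup|\Phi|$, applied to $\Phi=\mathrm{sign}(u-\mathbb Eu)$, gives (A.8). ∎
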